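\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\vspace{4pt}\noindent\textbf{Remark.}}{\qed\vspace{4pt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Burn}{\mathrm{Burn}}
\newcommand{\dv}{\mathrm{div}}

\numberwithin{equation}{section}

\begin{document}
\title[Volume forms and cylinders in hypersurfaces]{A birational invariant of volume forms, and cylinders in hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
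We attach to any rational volume form a class in the Burnside group of birational types, and we show that it obstructs the existence of $\A^1$-cylinders. We deduce that, in every dimension, a very general projective hypersurface of degree at least $7$ contains no cylinder, and that its affine cone admits no non-trivial action of the additive group. For affine hypersurfaces and for complements of projective hypersurfaces, the same holds from degree $5$ on.

\vspace{5pt} \noindent MSC 2020: 14R20, 14E08, 14J45, 14J70, 13N15
\end{abstract}

\maketitle

\section{Introduction}
Let $V$ be a smooth complex hypersurface of degree $d$ in $\PP^{n+1}$, with $n\geq 3$. A cylinder in $V$ is a non-empty open subvariety of the form $Z\times \A^1$. By work of Kishimoto, Prokhorov and Zaidenberg \cite{KPZ}, $V$ contains a cylinder if and only if the additive group $\Ga$ acts non-trivially on the affine cone over $V$. Quadrics contain cylinders, and hypersurfaces of degree $d\geq n+2$ do not. What happens in between is a basic open case of the problem of deciding which Fano varieties are cylindrical; see the survey \cite{CPPZ}. Even for the cone over the Fermat cubic surface, the existence of a $\Ga$-action was a question of Flenner and Zaidenberg \cite{FZ}, answered negatively by Cheltsov, Park and Won \cite{CPW}. In higher dimension, one can use that a cylindrical variety is ruled. Koll\'ar \cite{kollar} proved that a very general $V$ is not ruled if $d\geq 2\lceil (n+3)/3\rceil$. To our knowledge, no fixed degree was known in which cylinders can be excluded for all $n$.

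In this article, we show that degree $7$ suffices. Our first main result (Theorem \ref{criterion}) concerns a smooth projective variety $X$ with a smooth prime divisor $D$ such that $K_X$ is a rational multiple of $D$. It states that, if $X\setminus D$ contains a cylinder, then $X$ is birational to $D\times \PP^1$. Our second main result (Theorem \ref{main}) states that, for every $n\geq 3$ and every $d\geq 7$, a very general hypersurface $V$ contains no cylinder, and its affine cone has no non-trivial $\Ga$-action. It follows that the only automorphisms of this cone are the scalar multiplications (Corollary \ref{aut}). When $n$ is large with respect to $d$, these hypersurfaces are unirational \cite{HMP} and have large Fano index. We also prove that there is no cylinder in a very general affine hypersurface of degree $d\geq 5$, nor in the complement of a very general projective hypersurface of degree $d\geq 5$ (Theorem \ref{affine}). Our method does not settle the smallest degrees; we say what remains open at the end of the paper.

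Cylinders in affine varieties of the form $X\setminus D$ were studied by Dubouloz and Kishimoto \cite{DK}, who excluded them in certain affine cubic threefolds by means of the Clemens--Griffiths theorem. For $\Ga$-actions on complements of hypersurfaces, see Cheltsov, Dubouloz and Park \cite{CDP} and Park \cite{park}. Our results on hypersurfaces use the stable irrationality theorem of Hotchkiss \cite{hotchkiss}, which extends that of Schreieder \cite{schreieder}, and a theorem of Shinder \cite{shinder} on the variation of stable birational types. Stable irrationality is not by itself an obstruction to the existence of a cylinder, since $Z$ can be any variety. It becomes one through Theorem \ref{criterion}.

The proof of that theorem rests on an invariant of rational pluricanonical forms with arbitrary poles (Proposition \ref{invariant}). It is an alternating sum over strata, modelled on the formulas of Nicaise and Shinder \cite{NS} and of Kontsevich and Tschinkel \cite{KT} for the specialization of birational types. As in those papers, independence of the model is checked by weak factorization. What is particular to our sum is that the strata are selected by the order of the poles of the form. Burnside groups of forms with logarithmic poles were introduced by Chambert-Loir, Kontsevich and Tschinkel \cite{CLKT}; the forms that matter here are not logarithmic. Our invariant is also reminiscent of Veys' motivic principal value integrals \cite{veys}.

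\bigskip

The paper is organized as follows. Section \ref{sec-prelim} collects some facts on locally nilpotent derivations, and states the results on stable birational types that we use. In Section \ref{sec-class}, we construct the class of a pluricanonical form. Section \ref{sec-affine} shows that this class vanishes on cylinders, and applies this to smooth affine varieties. The invariant gives no information on a cone, so Section \ref{sec-cone} proceeds differently: we degenerate the cone to a non-normal one, on which every $\Ga$-action has to preserve a smooth affine hypersurface.

\section{Preliminaries}\label{sec-prelim}
\subsection{Some notation}
We work over $\C$, and varieties are irreducible. We denote by $\Burn_n$ the free abelian group on the birational equivalence classes of varieties of dimension $n$. If $Y$ is a smooth scheme of finite type and of pure dimension $n$, then $[Y]\in \Burn_n$ is the sum of the classes of its connected components; in particular, $[\emptyset]=0$. Two varieties are stably birational if they become birational after multiplication with suitable projective spaces.

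Let $W$ be a finite-dimensional space of polynomials that is spanned by monomials. We call an element of $W$ \textit{generic} if its coefficients with respect to these monomials are algebraically independent over $\Q$. The generic elements form the complement of a countable union of hypersurfaces in $W$, and any two of them are conjugate under a field automorphism of $\C$. All the properties that we will consider are invariant under such conjugations. Such a property therefore holds for a very general element of $W$ if and only if it holds for one generic element, if and only if it holds for all of them. We use the same terminology for the hypersurfaces defined by these polynomials.

\subsection{Rigid rings}\label{subsec-rigid}
Let $A$ be a finitely generated $\C$-algebra which is a domain. A $\C$-linear derivation $\partial$ of $A$ is locally nilpotent if every element of $A$ is killed by a power of $\partial$. Such derivations correspond, via the exponential map, to $\Ga$-actions on $\Spec A$. One says that $A$, or $\Spec A$, is \textit{rigid} if the only locally nilpotent derivation of $A$ is zero. We refer to \cite{freudenburg} for the general theory, and we recall two elementary facts.
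\begin{enumerate}
\item If $\Ga$ acts on a variety, then every invertible regular function is invariant, because it is constant on each orbit.
\item If $A$ is not rigid, then $\Spec A$ contains a cylinder. Indeed, if $\partial\neq 0$ is locally nilpotent, there is an element $s$ with $b=\partial s\neq 0$ and $\partial b=0$, and then $A_b$ is a polynomial ring in $s$ over $(\ker \partial)_b$.
\end{enumerate}

The next lemma is a form of the standard technique of passing to the leading term of a derivation.

\begin{lemma}\label{special}
Let $W\subset \C[x]=\C[x_1,\ldots,x_N]$ be spanned by finitely many monomials, and assume that a generic element $f$ of $W$ is irreducible. If $W$ contains an irreducible polynomial $f_0$ such that $\C[x]/(f_0)$ is rigid, then $\C[x]/(f)$ is rigid.
\end{lemma}
\begin{proof}
Assume that $\C[x]/(f)$ is not rigid. Choose $f_1\in W$ whose coefficients are algebraically independent over the field generated by the coefficients of $f_0$. Let $K$ be the field of complex Puiseux series in $t$. The coefficients of $f_0+tf_1$ are algebraically independent over $\Q$. Since $K$ is algebraically closed and has the same cardinality as $\C$, there is a field isomorphism $\C\rightarrow K$ that sends $f$ to $f_0+tf_1$. Hence, $K[x]/(f_0+tf_1)$ is a domain, and it has a non-zero $K$-linear locally nilpotent derivation $\partial$. This derivation is defined over $\C((\tau))$, for some root $\tau$ of $t$. Put
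$$A=\C[[\tau]][x]/(f_0+tf_1).$$
The ring $A$ has no $\tau$-torsion, because $f_0\neq 0$. So it is a Noetherian domain, with $A/\tau A=\C[x]/(f_0)$, and $\bigcap_j \tau^jA=0$ by Krull's theorem. Multiplying $\partial$ by an integer power of $\tau$, we may thus assume that the elements $\partial x_i$ all belong to $A$, and do not all belong to $\tau A$. Then $\partial$ induces a non-zero locally nilpotent derivation of $A/\tau A$, which is a contradiction.
\end{proof}

\subsection{Stable birational types of hypersurfaces}
We will use the following two theorems.

\begin{theorem}[Hotchkiss {\cite[Thm\,4.1]{hotchkiss}}]\label{hot}
For $n\geq 1$ and $d\geq 5$, a very general hypersurface of degree $d$ in $\PP^{n+1}$ is not stably rational.
\end{theorem}

\begin{theorem}[Shinder \cite{shinder}]\label{shi}
Assume that $d\leq n+1$, and that some smooth hypersurface of degree $d$ in $\PP^{n+1}$ is not stably rational. Then the members of a very general pair of hypersurfaces of degree $d$ in $\PP^{n+1}$ are not stably birational to each other.
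\end{theorem}

\section{The birational class of a pluricanonical form}\label{sec-class}
\subsection{Definitions}
Let $M$ be a variety of dimension $n$, and let $\omega$ be a non-zero rational $m$-canonical form on $M$, for some $m\geq 1$. An \textit{snc model} of $(M,\omega)$ is a smooth projective variety $Y$, endowed with a birational map to $M$, such that the support of $\dv_Y(\omega)$ is a strict normal crossing divisor. Such models exist by resolution of singularities. We write
$$\dv_Y(\omega)=m\sum_{i\in I}(a_i-1)E_i,$$
where the $E_i$ are the prime components of this divisor and $a_i\in \Q$, and we put
$$N=\{i\in I\,|\,a_i\leq 0\}.$$
If $m=1$, the divisors $E_i$ with $i\in N$ are simply the poles of $\omega$. For $J\subset I$, we put $E_J=\bigcap_{i\in J}E_i$, with $E_\emptyset=Y$. This scheme is smooth, and it is empty or of pure dimension $n-|J|$.

\begin{definition}\label{defclass}
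The class of $\omega$ on the snc model $Y$ is
$$\beta(Y,\omega)=\sum_{J\subset N}(-1)^{|J|}\,[E_J\times \PP^{|J|}]\ \in \Burn_n.$$
\end{definition}

\subsection{Independence of the model}
We say that a smooth subvariety $Z$ of $Y$ has normal crossings with a divisor if, at each point of $Z$, there are local coordinates such that $Z$ is a coordinate subspace and the components of the divisor through this point are coordinate hyperplanes.

\begin{lemma}\label{blowup}
Let $Y$ be an snc model of $(M,\omega)$, and let $Y'\rightarrow Y$ be the blow-up of a smooth closed subvariety $Z$ that has normal crossings with $\dv_Y(\omega)$. Then $Y'$ is an snc model, and $\beta(Y',\omega)=\beta(Y,\omega)$.
\end{lemma}
\begin{proof}
The first assertion is clear. We may assume that $Z$ has codimension $r\geq 2$. Denote by $E'_0$ the exceptional divisor, and by $E'_i$ the strict transform of $E_i$. Put $I_Z=\{i\in I\,|\,Z\subset E_i\}$ and $P=I_Z\cap N$. Then $|I_Z|\leq r$, and the order of $\omega$ along $E'_0$ is $m(a_0-1)$, with
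\begin{equation}\label{discrep}
a_0=r-|I_Z|+\sum_{i\in I_Z}a_i.
\end{equation}
For $B\subset N\setminus P$, we put
$$z_B=[(Z\cap E_B)\times \PP^{r+|B|}]\ \in \Burn_n.$$
The following two facts can be read off in local coordinates.

(a) For $J\subset N$, the scheme $E'_J$ is the blow-up of $E_J$ along $E_J\cap Z$. Its components are therefore birational to those components of $E_J$ that are not contained in $Z$. A component of $E_J$ can lie in $Z$ only if $|P|=r$ and $J=P\cup B$ with $B\subset N\setminus P$. In that case, the components that lie in $Z$ are those of $Z\cap E_B$.

(b) For $A\subset P$ and $B\subset N\setminus P$, the scheme $E'_0\cap E'_{A\cup B}$ is empty if $|A|=r$. Otherwise, it is the projectivization of a vector bundle of rank $r-|A|$ on $Z\cap E_B$, so that its product with $\PP^{1+|A|+|B|}$ has class $z_B$.

By (b), if $a_0\leq 0$, the terms of $\beta(Y',\omega)$ that involve $E'_0$ add up to
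\begin{equation}\label{new}
\sum_{B\subset N\setminus P}(-1)^{1+|B|}z_B\sum_{A\subset P,\ |A|<r}(-1)^{|A|}.
\end{equation}

\textit{Case 1.} Suppose that $a_0>0$. Then $|P|<r$ by (\ref{discrep}). No term of $\beta(Y',\omega)$ involves $E'_0$, and the other terms are unchanged by (a).

\textit{Case 2.} Suppose that $a_0\leq 0$ and $|P|<r$. By (\ref{discrep}), the set $P$ is not empty, so the inner sum in (\ref{new}) vanishes. The other terms are again unchanged by (a).

\textit{Case 3.} Suppose that $a_0\leq 0$ and $|P|=r$. The inner sum in (\ref{new}) equals $-(-1)^r$, so (\ref{new}) equals $\sum_B(-1)^{r+|B|}z_B$. By (a), this is exactly the contribution to $\beta(Y,\omega)$ of the components that lie in $Z$.
\end{proof}

\begin{prop}\label{invariant}
The class $\beta(Y,\omega)$ does not depend on the snc model $Y$.
\end{prop}
\begin{proof}
Let $Y_1$ and $Y_2$ be snc models, and choose a common dense open subvariety $U$ on which $\omega$ has neither zeros nor poles. By Hironaka's principalization theorem, we can make $Y_j\setminus U$ into a strict normal crossing divisor by a sequence of blow-ups, whose centers are smooth, lie outside $U$, and have normal crossings with the union of the exceptional divisors and the transform of $\dv_{Y_j}(\omega)$. By Lemma \ref{blowup}, this does not change $\beta(Y_j,\omega)$. So we may assume that $Y_1\setminus U$ and $Y_2\setminus U$ are strict normal crossing divisors.

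The weak factorization theorem \cite[Thm\,0.3.1]{AKMW} now provides a chain of blow-ups and blow-downs from $Y_1$ to $Y_2$, through smooth projective compactifications of $U$ with strict normal crossing boundary, such that each center is smooth, lies in the boundary and has normal crossings with it. On each of these compactifications, the divisor of $\omega$ is supported on the boundary. Hence, Lemma \ref{blowup} applies to every step.
\end{proof}

We denote this common value by $\beta(M,\omega)$. It only depends on the function field of $M$ and on $\omega$.

\section{Cylinders in smooth affine varieties}\label{sec-affine}
\subsection{The obstruction}
\begin{prop}\label{vanish}
Let $M$ be a smooth variety, and let $\omega$ be a regular, nowhere vanishing $m$-canonical form on $M$. If $M$ contains a cylinder, then $\beta(M,\omega)=0$.
\end{prop}
\begin{proof}
Let $Z\times \A^1$ be a cylinder in $M$, and denote by $s$ the coordinate on $\A^1$. The variety $Z$ is smooth. Shrinking it, we may assume that it carries a nowhere vanishing form $\theta$ of top degree. On the cylinder, we have $\omega=u\cdot(\theta\wedge ds)^{\otimes m}$ with $u$ an invertible function, and $u$ is necessarily the pull-back of a function on $Z$.

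Let $T$ be an snc model of $(Z,u\,\theta^{\otimes m})$, with associated divisors $E_i$ and index set $N$. The divisor of $\omega$ on $Y=T\times \PP^1$ is
$$\dv_T(u\,\theta^{\otimes m})\times \PP^1-2m\,(T\times\{\infty\}).$$
So $Y$ is an snc model of $(M,\omega)$, and the component $T\times \{\infty\}$ has $a=-1$. Each $J\subset N$ thus gives rise to two terms in $\beta(Y,\omega)$, namely
$$(-1)^{|J|}[E_J\times \PP^1\times \PP^{|J|}]\quad \mbox{and}\quad (-1)^{|J|+1}[E_J\times\{\infty\}\times \PP^{|J|+1}].$$
They cancel, and there are no other terms.
\end{proof}

\begin{theorem}\label{criterion}
Let $X$ be a smooth projective variety, and let $D$ be a smooth prime divisor on $X$ such that $K_X$ is $\Q$-linearly equivalent to a rational multiple of $D$. If $X\setminus D$ contains a cylinder, then $X$ is birational to $D\times \PP^1$.
\end{theorem}
\begin{proof}
For some $m\geq 1$, there is a rational $m$-canonical form $\omega$ on $X$ with divisor $m(a-1)D$, where $a\in \Q$. The variety $X$ is an snc model, and
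$$\beta(X,\omega)=\left\{\begin{array}{ll}[X]&\mbox{ if }a>0,\\ {[X]}-[D\times \PP^1]&\mbox{ if }a\leq 0.\end{array}\right.$$
By Propositions \ref{invariant} and \ref{vanish}, this class is zero. Since $\Burn_n$ is free on the birational equivalence classes, we must have $a\leq 0$ and $[X]=[D\times \PP^1]$.
\end{proof}

\begin{cor}\label{complement}
Let $V$ be a smooth hypersurface in $\PP^{n+1}$, with $n\geq 1$. If $\PP^{n+1}\setminus V$ contains a cylinder, in particular if it is not rigid, then $V\times \PP^1$ is rational.
\end{cor}
\begin{proof}
Apply Theorem \ref{criterion} to $X=\PP^{n+1}$ and $D=V$.
\end{proof}

\subsection{Affine hypersurfaces}
\begin{prop}\label{affhyp}
Let $n\geq 2$, and assume that some smooth hypersurface of degree $e$ in $\PP^{n+1}$ is not stably rational. Then a generic hypersurface of degree $e$ in $\A^{n+1}$ contains no cylinder. In particular, it is rigid.
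\end{prop}
\begin{proof}
For a form $G$ of degree $e$ in $x_0,\ldots,x_{n+1}$, we denote by $X_G$ its zero locus in $\PP^{n+1}$. If $G$ is generic, then $X_G$ is smooth, $D=X_G\cap\{x_0=0\}$ is a smooth prime divisor, and $K_{X_G}\sim (e-n-2)D$. Assume that $X_G\setminus D$ contains a cylinder. Then $X_G$ is ruled, so that $e\leq n+1$, and $X_G$ is birational to $D\times \PP^1$ by Theorem \ref{criterion}. Conjugating and permuting the variables, we find that $X_G$ is stably birational to $X_G\cap \{x_i=0\}$ for \textit{every} generic $G$ and \textit{every} $i$.

Now let $G$ and $G'$ be forms of degree $e$ whose coefficients, taken together, are algebraically independent over $\Q$. Put $G_0=G$. For $i=0,\ldots,n+1$, let $G_{i+1}$ be the form obtained from $G_i$ by replacing the coefficient of each monomial divisible by $x_i$ by the corresponding coefficient of $G'$. All the forms $G_i$ are generic, and $G_{n+2}=G'$. Moreover, $X_{G_i}$ and $X_{G_{i+1}}$ have the same intersection with $\{x_i=0\}$, so they are stably birational. Hence, $X_G$ and $X_{G'}$ are stably birational. This contradicts Theorem \ref{shi}.
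\end{proof}

\begin{theorem}\label{affine}
Let $n\geq 2$ and $d\geq 5$. The following affine varieties contain no cylinder, and are rigid:
\begin{enumerate}
\item a very general hypersurface of degree $d$ in $\A^{n+1}$,
\item the complement of a very general hypersurface of degree $d$ in $\PP^{n+1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Combine Theorem \ref{hot} with Proposition \ref{affhyp}, resp. Corollary \ref{complement}.
\end{proof}

\section{Cylinders in projective hypersurfaces}\label{sec-cone}
\subsection{Degeneration to a non-normal cone}
The natural volume form on the affine cone over a smooth Fano hypersurface $V$ has class $[V\times \PP^1]-[V\times \PP^1]=0$. So Proposition \ref{vanish} cannot be applied directly, and we first reduce to a smooth affine hypersurface.

\begin{prop}\label{cone}
Let $n\geq 2$ and $e\geq 1$, and assume that a generic hypersurface of degree $e$ in $\A^{n+1}$ is rigid. Then for each $d\geq e+2$, the affine cone over a generic hypersurface of degree $d$ in $\PP^{n+1}$ is rigid.
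\end{prop}
\begin{proof}
We use coordinates $x_1,\ldots,x_n,y$ on $\A^{n+1}$. Let $W$ be the space spanned by $y^d$ and the monomials of degree at most $e$, and let
$$h=c\,y^d+g(x,y)$$
be a generic element of $W$, with $g$ of degree $e$. By Bertini's theorem, the hypersurface $H=\{h=0\}$ in $\A^{n+1}$ is smooth and irreducible. The polynomial $g$ belongs to $W$ and defines a rigid hypersurface, so $H$ is rigid by Lemma \ref{special}.

Consider the homogenization
$$f_0=z^d\,h(x/z,y/z)=c\,y^d+z^{d-e}\,G(x,y,z),$$
where $G$ is a form of degree $e$. The form $f_0$ is irreducible; let $C\subset \A^{n+2}$ be its zero locus. The open subset $C\cap\{z\neq 0\}$ is isomorphic to $\Gm\times H$, with $z$ as the first projection, and hence it is smooth. At a point of $C$ with $z=0$, we also have $y=0$. Since $d-e\geq 2$, the form $f_0$ lies in the ideal $(y,z)^2$, so this point is singular. Therefore, $\Gm\times H$ is precisely the smooth locus of $C$.

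Any $\Ga$-action on $C$ preserves the smooth locus. The function $z$ is invertible there, so it is invariant. Thus the action preserves each fiber $\{\lambda\}\times H$, and it is trivial on this fiber because $H$ is rigid. These fibers cover a dense open subset of $C$, so $C$ is rigid. We conclude by applying Lemma \ref{special} to $f_0$ and the space of all forms of degree $d$ in $x_1,\ldots,x_n,y,z$.
\end{proof}

\subsection{Cylinders and automorphisms}
We need one direction of the criterion in \cite{KPZ}. In our situation the proof is short, and we include it.

\begin{lemma}\label{kpz}
Let $V$ be a smooth hypersurface in $\PP^{n+1}$, with $n\geq 3$. If $V$ contains a cylinder, then its homogeneous coordinate ring $A$ is not rigid.
\end{lemma}
\begin{proof}
Let $U=Z\times \A^1$ be a cylinder in $V$. Since $Z$ is smooth, every line bundle on $U$ comes from $Z$. Shrinking $Z$, we may assume that $Z$ is affine and that $\mathcal{O}_V(1)$ is trivial on $U$. Then $V\setminus U$ is a divisor. By the Lefschetz theorem and projective normality, it is the zero locus of a homogeneous element $b$ of $A$. The scheme $\Spec A_b$ is the $\Gm$-bundle associated to $\mathcal{O}_V(-1)|_U$, so that
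$$A_b\cong \mathcal{O}(Z)[v,v^{-1}][s].$$
The locally nilpotent derivation $\partial/\partial s$ kills the unit $b$. Hence, $b^j\,\partial/\partial s$ is non-zero and locally nilpotent for all $j$, and for large $j$ it maps $A$ to itself.
\end{proof}

\begin{theorem}\label{main}
Let $n\geq 3$ and $d\geq 7$, and let $V$ be a very general hypersurface of degree $d$ in $\PP^{n+1}$. Then $V$ contains no cylinder, and the affine cone over $V$ is rigid.

More generally, this holds for $d\geq e+2$ whenever some smooth hypersurface of degree $e$ in $\PP^{n+1}$ is not stably rational.
\end{theorem}
\begin{proof}
The second statement follows from Propositions \ref{affhyp} and \ref{cone} and Lemma \ref{kpz}. By Theorem \ref{hot}, we can always take $e=5$.
\end{proof}

The passage from rigidity to automorphisms in the next corollary is well known; see for instance \cite{AG}.

\begin{cor}\label{aut}
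If $n\geq 3$ and $d\geq 7$, then every automorphism of the affine cone over a very general hypersurface $V$ of degree $d$ in $\PP^{n+1}$ is a scalar multiplication.
\end{cor}
\begin{proof}
Let $A$ be the homogeneous coordinate ring of $V$, let $\varepsilon$ be its Euler derivation, and let $\varphi$ be a $\C$-algebra automorphism of $A$. The derivation $\delta=\varphi\circ\varepsilon\circ\varphi^{-1}$ is diagonalizable, so each element of $A$ lies in a finite-dimensional $\delta$-stable subspace. Write $\delta$ as a finite sum of homogeneous derivations. The components of negative degree are locally nilpotent, so they vanish by Theorem \ref{main}. If the component of highest degree had positive degree, it would be locally nilpotent as well, since otherwise the degrees of the elements $\delta^j(b)$ would be unbounded for some homogeneous $b\in A$. Hence, $\delta$ has degree zero.

A very general $V$ has no non-trivial linear automorphisms \cite{MM}, so $\delta$ is a multiple of $\varepsilon$. As both derivations have the same eigenvalues, $\delta=\varepsilon$. Thus $\varphi$ preserves the grading. It induces a linear automorphism of $V$, which is the identity, so $\varphi$ is a scalar multiplication.
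\end{proof}

\begin{remark}
If one replaces Theorem \ref{hot} by Schreieder's earlier result \cite{schreieder}, which gives stable irrationality for $n\geq 3$ and $e\geq \log_2 n+2$, then Theorem \ref{main} still yields the bound $d\geq \log_2 n+4$.

In every dimension $n$ in which the very general quartic is not stably rational, the same proofs give Theorem \ref{affine} for $d=4$ and Theorem \ref{main} for $d=6$. We refer to \cite{ottem} and \cite{BBPZ} for recent results on quartics. Quadrics are rational, so Theorem \ref{main} can never apply to projective hypersurfaces of degree $3$ or $4$. Degree $5$ would follow from the stable irrationality of the very general cubic of dimension $n$. Finally, our arguments concern very general hypersurfaces, and they leave open whether some special smooth hypersurface of degree at least $3$ contains a cylinder.
\end{remark}

\end{document}
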